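# Eisenstein series for torsion classes, with applications to Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a Levi subgroup of a reductive group $G$ over a number field. We show that, at suitable levels and over any coefficient ring, the compactly supported cohomology complex of $M$ is a direct summand of that of $G$, with a Hecke-equivariant inclusion. We give two applications. First, we remove the nilpotent ideal from Scholze's Galois determinants for $\mathrm{GL}_n$ over an imaginary CM field $F$, whenever $F/F^+$ is unramified above $p$, with no hypothesis on the residual representation. Second, we prove that the Serre-type conjecture of Ash, Doud, Pollack and Sinnott passes to block-diagonal direct sums, for any number of summands, all conductors and all primes.

## 1. Introduction

### 1.1. Previous results

Two problems about torsion classes require moving Hecke eigenclasses from a Levi subgroup to the ambient group.

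**Direct sums.** The conjecture of [AS, ADP] predicts a level, nebentype and weight in which an odd semisimple representation $\rho:G_{\mathbb Q}\to \mathrm{GL}_n(\overline{\mathbb F}_p)$ occurs in the homology of a congruence subgroup of $\mathrm{SL}_n(\mathbb Z)$. If the constituents of $\rho$ occur, does $\rho$? Ash and Doud proved this, always for squarefree conductor, for the following sums:

- a character and an odd two-dimensional representation, with $p>3$ [AD1];
- characters and one representation of dimension two or of odd dimension, occurring in top degree, with $p>n+1$ [AD2];
- two odd two-dimensional representations [AD3];
- two representations of equal odd dimension, assuming small weights or a vanishing conjecture [AD4].

**The nilpotent ideal.** Scholze [Sch] attached Galois determinants to the integral cohomology of $\mathrm{GL}_n$ over a CM field $F$, by viewing $\mathrm{GL}_n$ as a Levi subgroup of $U(n,n)$. They take values in the Hecke algebra only modulo a nilpotent ideal $I$. One expects $I=0$; see [CG, Conjecture B] and [NT, §1]. The best results we know all localize at a non-Eisenstein maximal ideal.

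- Newton and Thorne [NT] obtain $I^4=0$ when $F/F^+$ is unramified above $p$. They obtain $I=0$ if $p$ is unramified in $F$, the level is prime to $p$, and the weight is regular and small relative to $p$.
- Caraiani, Gulotta, Hsu, Johansson, Mocz, Reinecke and Shih [CGH+] obtain $I=0$ when $p$ splits completely in $F$.

The ideal is still present in recent work such as [He].

These arguments pass through the boundary, or a spectral sequence replacing it. Boundary strata can cancel one another, and the excision sequence introduces nilpotents. Without a non-Eisenstein hypothesis one sees only the interior cohomology of $M$, and only as a subquotient; see [AHTW, §1]. We construct a map that avoids boundary cohomology.

### 1.2. The splitting theorem

Let $G$ be a connected reductive group over a number field $F$. Let $P=MU$ be a parabolic subgroup, $\bar U$ the opposite unipotent radical, and $d$ the difference of the semisimple $F$-ranks of $G$ and $M$. Write $G_f$ for the finite adelic points, and $X^G_K$ for the locally symmetric space of level $K$.

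**Theorem 1.** *Let $K=\prod K_v\subset G_f$ be a neat compact open subgroup with $K\cap P_f=K_MK_U$, where $K_M=K\cap M_f$ and $K_U=K\cap U_f$. Suppose that*
$$K_{v_0}\subset P(F_{v_0})\,\bar U(F_{v_0})\quad\text{for one finite place }v_0. \tag{1}$$
*Let $S$ be a finite set of places outside which $G(F_v)=P(F_v)K_v$. Let $\Lambda$ be a commutative ring, $V$ a $\Lambda[K_S]$-module, and $W$ a $K_M$-direct summand of $V$ fixed pointwise by $K_U$. Then there are morphisms in the derived category $\mathbf D(\Lambda)$*
$$R\Gamma_c(X^M_{K_M},W)[-d]\xrightarrow{\ E\ }R\Gamma_c(X^G_K,V)\xrightarrow{\ R\ }R\Gamma_c(X^M_{K_M},W)[-d]$$
*such that $RE=\mathrm{id}$ and $tE=E\,\mathcal S(t)$ for every Hecke operator $t$ away from $S$. Here $\mathcal S$ is the unnormalized Satake transform.*

In particular, every mod $p$ eigensystem in the compactly supported cohomology of $M$ transfers to $G$ (Corollary 2.4). This is functoriality for Levi subgroups, for torsion classes.

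### 1.3. Removing the nilpotent ideal

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_p$, with uniformizer $\varpi$. Let $S$ be a finite set of rational primes containing $p$ and the primes ramified in $F$.

Let $K=\prod K_v\subset\mathrm{GL}_n(\widehat{\mathcal O}_F)$ be open, and maximal outside $S$. Assume that $K$ is *small*: for some prime $q\ne p$ its elements are $\equiv1 \bmod q$ (mod $4$ if $q=2$). For a dominant weight $\lambda=(\lambda_\tau)$, let $M_\lambda$ be the tensor product of the corresponding dual Weyl modules over $\mathcal O$. For $v$ outside $S$ put
$$h_v(X)=\sum_{j=0}^n(-1)^jq_v^{j(j-1)/2}T_{v,j}X^j ,$$
where the $T_{v,j}$ are the usual Hecke operators. For a complex $C$ with Hecke action, let $\mathbb T(C)$ be the image of the spherical Hecke algebra away from $S$ in the endomorphisms of $C$ in the derived category. It surjects onto the Hecke algebra of $H^*(C)$.

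**Theorem 2.** *Assume that the places of $F^+$ above $p$ are unramified in $F$. Let $C$ be $R\Gamma(X_K,M_\lambda)$ or $R\Gamma_c(X_K,M_\lambda)$. There is a unique continuous $n$-dimensional determinant $D$ of $G_{F,S}$, with values in $\mathbb T(C)$, such that*
$$D(1-X\,\mathrm{Frob}_v)=h_v(X)\qquad\text{for all $v$ outside $S$.}$$
*If the residual representation at a maximal ideal $\mathfrak m$ is absolutely irreducible, then the localization of $D$ comes from a continuous representation $G_{F,S}\to\mathrm{GL}_n(\mathbb T(C)_{\mathfrak m})$.*

The prime $p$ may split or ramify arbitrarily in $F^+$. The hypothesis on $F/F^+$ is that of [NT], whose theorem on $U(n,n)$ we quote. As in [Sch], that theorem relies on the endoscopic classification unless $F$ contains an imaginary quadratic field.

### 1.4. Direct sums

We use the conventions of [AD1]. Put $\mathbb F=\overline{\mathbb F}_p$ and let $\omega$ be the mod $p$ cyclotomic character. Call $\lambda\in\mathbb Z^n$ *restricted* if it is non-increasing with successive differences at most $p-1$. Let $F(\lambda)$ be the simple right $\mathbb F[\mathrm{GL}_n(\mathbb F_p)]$-module of highest weight $\lambda$, and let $|\lambda|$ be the sum of the entries.

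For $p\nmid N$, the group $\Gamma_0(N)\subset \mathrm{SL}_n(\mathbb Z)$ consists of the matrices with first row $\equiv(*,0,\dots,0)\bmod N$. A character $\varepsilon$ mod $N$ is evaluated on the upper left entry. We say that $\rho$ *occurs in type* $(N,\varepsilon,\lambda)$ if $H_*(\Gamma_0(N),F(\lambda)\otimes\varepsilon)$ contains an eigenclass on which
$$h_\ell(X)=\sum_j(-1)^j\ell^{j(j-1)/2}T(\ell,j)X^j$$
acts as $\det(1-X\rho(\mathrm{Frob}_\ell))$ for all $\ell\nmid pN$. The action of $T(\ell,n)$ then gives
$$\det\rho=\varepsilon\,\omega^{|\lambda|+n(n-1)/2}. \tag{2}$$

**Theorem 3.** *Let $p$ be any prime. For $1\le i\le r$, let $\tau_i$ be an irreducible representation of dimension $n_i$ occurring in type $(N_i,\varepsilon_i,\lambda_i)$. Suppose that the concatenation $\lambda=(\lambda_1,\dots,\lambda_r)$ is restricted, and that:*

*(a) the sign $\varepsilon_i(-1)(-1)^{|\lambda_i|}\in\mathbb F$ is the same for all $i$ with $n_i$ odd;*

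*(b) there are no $i\neq j$ with $N_i=N_j=1$, $\tau_i\cong\tau_j$ and $\lambda_i=\lambda_j$.*

*Put $m_i=n_{i+1}+\dots+n_r$. Then $\bigoplus_i\tau_i\otimes\omega^{m_i}$ occurs in type $(\prod N_i,\prod\varepsilon_i,\lambda)$.*

Adding a multiple of $p-1$ to all entries of $\lambda_i$ does not change $F(\lambda_i)$. So we can always arrange that $\lambda$ is restricted and drops strictly between blocks, and then (b) is automatic. Condition (a) follows from the strict parity condition of [ADP].

**Corollary 4.**

1. *For a block-diagonal Levi subgroup, [ADP, Conjecture 3.1] holds for $\rho$ if it holds for the irreducible constituents of $\rho$.*
2. *Let $\rho$ be any sum of characters and odd irreducible two-dimensional representations. If $p>2$, assume that the multiplicities of $\pm1$ as eigenvalues of complex conjugation differ by at most one. Then $\rho$ occurs with its Serre level and nebentype. If $p>3$, then [ADP, Conjecture 3.1] holds for $\rho$ and every block-diagonal Levi subgroup.*
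3. *For $p>3$, [AD1, Conjecture 2.4] holds for all conductors.*

We do not treat even two-dimensional constituents, Levi subgroups with interleaved blocks, or local-global compatibility at places in $S$.

## 2. The Eisenstein map

The map $E$ will be an Eisenstein series, that is, a sum over $P(F)\backslash G(F)$. We evaluate it on elements of the Steinberg module, and this makes the sum finite.

### 2.1. A model for compactly supported cohomology

We use right modules; a left module becomes a right module by $vk=k^{-1}v$. For any compact open $K=K_SK^S$ and any $\Lambda[K_S]$-module $V$, put
$$\mathcal A_K(V)=\{f:G_f\to V \mid f(gk)=f(g)k\ \text{ for } k\in K\}.$$
The group $G(F)$ acts by $(\gamma f)(g)=f(\gamma^{-1}g)$. A double coset $t=\bigsqcup g_iK_v$ with $v\notin S$ acts by $(tf)(g)=\sum f(gg_i)$. These actions commute.

Let $r_G$ be the semisimple $F$-rank of $G$. Let $\mathcal B_G$ be the set of minimal parabolic $F$-subgroups, which are the chambers of the Tits building. The Steinberg module $\mathrm{St}_G\subset\mathbb Z[\mathcal B_G]$ is the top reduced homology of the building, and is $\mathbb Z$ if $r_G=0$. It consists of the finitely supported functions whose sum over the chambers adjacent to any panel vanishes. By the Solomon–Tits theorem, it is the only reduced homology of the building, and it is generated by the fundamental classes of apartments.

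Let $C^q_G(K,V)$ be the module of $G(F)$-equivariant maps
$$c:G(F)^{q+1}\times \mathrm{St}_G\to\mathcal A_K(V)$$
that are additive in the last variable, with the usual homogeneous differential. As $\mathrm{St}_G$ is $\mathbb Z$-free, this complex computes $R\mathrm{Hom}_{G(F)}(\mathrm{St}_G,\mathcal A_K(V))$. Hecke operators act on it through $\mathcal A_K(V)$.

**Lemma 2.1.** *If $K$ is neat, then $C_G(K,V)\cong R\Gamma_c(X^G_K,V)[r_G]$ in $\mathbf D(\Lambda)$, compatibly with Hecke operators.*

*Proof.* Let $\bar X$ be the Borel–Serre bordification of the symmetric space, and $\Sigma$ the singular chain complex of $(\bar X,\partial\bar X)$. Then $R\Gamma_c(X^G_K,V)$, with its Hecke action, is computed by $\mathrm{Hom}_{G(F)}(\Sigma,\mathcal A_K(V))$.

The module $\mathcal A_K(V)$ is a finite sum of modules coinduced from neat arithmetic groups, and these act freely on $\bar X$. So this Hom complex is the derived Hom. By [BS, §8], $\bar X$ is contractible and $\partial\bar X$ has the homology of the building, equivariantly. Hence $\Sigma$ is quasi-isomorphic to $\mathrm{St}_G$ placed in homological degree $r_G$. ∎

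We use two facts about passing to $K'=K'_SK^S\subset K$.

- If $[K:K']$ is invertible in $\Lambda$, then the trace splits $C_G(K,V)\to C_G(K',V)$.
- If $K'$ is normal, then $\mathcal A_{K'}(V)$ is a coinduced $K/K'$-module. So there is a Hecke-equivariant Hochschild–Serre spectral sequence $H^a(K/K',H^bC_G(K',V))\Rightarrow H^{a+b}C_G(K,V)$.

### 2.2. Two maps of Steinberg modules

Let $A$ be the maximal $F$-split central torus of $M$, so that $M$ is the centralizer of $A$. The chambers contained in $P$ are the groups $B_MU$ with $B_M\in\mathcal B_M$. Restricting functions to these chambers gives a $P(F)$-equivariant map
$$\pi=\pi_P:\mathbb Z[\mathcal B_G]\to\mathbb Z[\mathcal B_M].$$
It preserves the panel condition, so $\pi(\mathrm{St}_G)\subset \mathrm{St}_M$.

If $B\in\mathcal B_G$ contains $A$, then it contains a maximal split torus of $M$, and so $B\cap M\in\mathcal B_M$. For $z\in\mathbb Z[\mathcal B_M]$ define
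$$(\iota z)(B)=\begin{cases}(-1)^{\operatorname{dist}(B,\,(B\cap M)U)}\,z(B\cap M)&\text{if }A\subset B,\\ 0&\text{otherwise,}\end{cases}$$
where dist is gallery distance.

**Lemma 2.2.** *This defines an $M(F)$-equivariant map $\iota:\mathbb Z[\mathcal B_M]\to\mathbb Z[\mathcal B_G]$ with $\pi\iota=\mathrm{id}$ and $\iota(\mathrm{St}_M)\subset\mathrm{St}_G$. In particular $\pi:\mathrm{St}_G\to\mathrm{St}_M$ is onto.*

*Proof.* Only finitely many chambers contain a given maximal split torus, so $\iota z$ has finite support. Equivariance and $\pi\iota=\mathrm{id}$ are clear.

Let $T\subset B_0\in\mathcal B_M$ be a maximal split torus, with apartment class $z=\sum_{B_M\supset T}(-1)^{\operatorname{dist}(B_M,B_0)}B_M$. Then $\iota z$ is supported on the chambers $B\supset T$. Within an apartment, distance is additive mod 2. Hence $(\iota z)(B)=(-1)^{\operatorname{dist}(B,B_0U)}$, so $\iota z$ is an apartment class of $G$. The classes $z$ generate $\mathrm{St}_M$. ∎

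Maps of this kind go back to Reeder [R]. For $\mathrm{GL}_n$ they underlie the Hopf algebras of [AMP, BCGP], whose compatibility of product and coproduct suggested formula (4) below.

### 2.3. The maps $E$ and $R$

For Theorem 3 we need slightly more general data than in Theorem 1. Write $b\mapsto\bar b$ for the projection $P\to M$. Suppose given:

- a compact open $K\subset G_f$, not necessarily neat, and a compact open $K_M\subset M_f$ containing the image of $K\cap P_f$; we put $K_M'=K\cap M_f\subset K_M$;
- a finite set $S$ outside which both groups are products of local factors, with $G(F_v)=P(F_v)K_v$ and $K_v\cap P=K_{M,v}(K_v\cap U)$;
- modules $V$ for $K_S$ and $W$ for $K_{M,S}$;
- maps $\alpha:W\to V$ and $\beta:V\to W$ with $\beta\alpha=\mathrm{id}$, such that $\alpha(w)k=\alpha(w\bar k)$ for $k\in K\cap P_f$, and $\beta$ is $K'_M$-equivariant.

Define $e:\mathcal A_{K_M}(W)\to\mathcal A_K(V)$ by
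$$(e\varphi)(bk)=\alpha(\varphi(\bar b))k\quad(b\in P_f,\ k\in K),\qquad e\varphi=0\text{ outside }P_fK .$$
This is well defined and $P(F)$-equivariant.

For $v\notin S$, write a double coset as $t=\bigsqcup b_iK_v$ with $b_i\in P(F_v)$. Its Satake transform $\mathcal S(t)(m)=\int_Ut(mu)\,du$ is $\sum_i\mathbf 1_{\bar b_iK_{M,v}}$. Since $P_fK$ is stable under right multiplication by $G(F_v)$, we get
$$t\,e=e\,\mathcal S(t). \tag{3}$$

Choose a map $\theta:G(F)\to M(F)$ with $\theta(1)=1$ and $\theta(bg)=\bar b\,\theta(g)$ for $b\in P(F)$. Define $E:C_M(K_M,W)\to C_G(K,V)$ by
$$(Ec)(g_0,\dots,g_q;z)=\sum_{\gamma\in P(F)\backslash G(F)}\gamma^{-1}\,e\,c\big(\theta(\gamma g_0),\dots,\theta(\gamma g_q);\pi(\gamma z)\big).$$
Each term depends only on the coset of $\gamma$. It vanishes unless $\gamma^{-1}P\gamma$ contains a chamber in the support of $z$. A chamber lies in exactly one conjugate of $P$, so the sum is finite. Reindexing shows that $Ec$ is $G(F)$-equivariant. The map $E$ commutes with the differential term by term, and $tE=E\,\mathcal S(t)$ by (3).

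Define a chain map $R:C_G(K,V)\to C_M(K'_M,W)$ by
$$(Rc)(m_0,\dots,m_q;z)=\beta\circ c(m_0,\dots,m_q;\iota z)\big|_{M_f}.$$
Every chamber in the support of $\iota z$ contains $A$. Therefore
$$(REc)(m_\bullet;z)=\sum_{\substack{\gamma\in P(F)\backslash G(F)\\ A\subset\gamma^{-1}P\gamma}}u_\gamma\,c\big(\theta(\gamma m_\bullet);\pi(\gamma\iota z)\big), \tag{4}$$
where
$$(u_\gamma\varphi)(m)=\beta\big((e\varphi)(\gamma m)\big)\qquad(m\in M_f).$$
We have $\theta|_{M(F)}=\mathrm{id}$, $\pi\iota=\mathrm{id}$ and $\beta\alpha=\mathrm{id}$. So the term $\gamma=1$ in (4) is the natural inclusion $C_M(K_M,W)\to C_M(K'_M,W)$.

### 2.4. Proof of Theorem 1

Here $K'_M=K_M$, and $\alpha,\beta$ are the inclusion and projection of the summand $W$. By Lemma 2.1, it suffices to show that $u_\gamma=0$ for every nontrivial coset in (4).

Suppose that $A\subset\gamma^{-1}P\gamma$ and $u_\gamma\ne0$. Then $\gamma m\in P_fK$ for some $m\in M_f$. By (1), $\gamma m_{v_0}\in P(F_{v_0})\bar u$ for some $\bar u\in\bar U(F_{v_0})$. Since $m_{v_0}$ centralizes $A$, we get $A\subset\bar u^{-1}P\bar u$. Thus for all $a\in A$,
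$$\bar u\,a\,\bar u^{-1}a^{-1}\in P\cap\bar U=1 .$$
So $\bar u$ centralizes $A$, whence $\bar u\in M\cap\bar U=1$. It follows that $\gamma\in P(F)$. ∎

### 2.5. Existence of suitable levels

**Lemma 2.3.** *Let $K_{M,v}\subset M(F_v)$ be compact open. There are arbitrarily small compact open subgroups $J\subset G(F_v)$, normalized by $K_{M,v}$, with $J\cap M\subset K_{M,v}$ and $J=(J\cap U)(J\cap M)(J\cap\bar U)$. The group $K_v=K_{M,v}J$ satisfies (1), and $K_v\cap P=K_{M,v}(J\cap U)$.*

*Proof.* Take a small compact open subgroup with an Iwahori decomposition, and intersect its finitely many $K_{M,v}$-conjugates. The intersection $J$ has an Iwahori decomposition because $U\times M\times\bar U\to G$ is injective. Then $K_v=(J\cap U)K_{M,v}(J\cap\bar U)$. ∎

**Corollary 2.4.** *Let $W$ be a finite-dimensional smooth module over $\mathbb F$. If an eigensystem $\phi$ occurs in $H^*_c(X^M_{K_M},W)$, then, away from a finite set of places, $\phi\circ\mathcal S$ occurs in $H_c^*(X^G_K,\mathbb F)$ for some $K$.*

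*Proof.* Enlarge $S$. At each $v\in S$ take $K_v$ to be a group $J$ as in Lemma 2.3, so small that $K$ is neat and $K\cap M_f$ acts trivially on $W$. By Hochschild–Serre, $\phi$ occurs at level $K\cap M_f$ with trivial coefficients. Apply Theorem 1. ∎

## 3. Proof of Theorem 2

Determinants are those of Chenevier [Ch, §§1–2]. We use three of their properties.

- **(D1)** A determinant on a group algebra is given by universal formulas (Amitsur's) in the coefficients of the characteristic polynomials of group elements. So it descends to any subring containing these coefficients, and to any quotient group through which these polynomials factor.
- **(D2)** Over a local ring, a determinant on a finite product of algebras is a product of determinants on the factors [Ch, Lemma 2.2].
- **(D3)** Over a complete local ring with finite residue field, a residually absolutely irreducible determinant comes from a representation [Ch, Theorem 2.22].

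Uniqueness in Theorem 2 follows from (D1) and the Chebotarev theorem. The last assertion is (D3). It remains to prove existence. In this section Frobenius elements are normalized as in [NT].

### 3.1. The input from Shimura varieties

Let $G=U(n,n)$ be the quasi-split unitary group over $F^+$, and $P=MU$ its Siegel parabolic. The lower right block identifies $M$ with $\operatorname{Res}_{F/F^+}\mathrm{GL}_n$. For each place $v$ of $F$ outside $S$ there is a Hecke polynomial $\tilde h_v(X)$ of degree $2n$ for $G$. It satisfies
$$\mathcal S(\tilde h_v)=h_v\,h_v^*, \tag{5}$$
where $h_v^*(X)=\prod_i(1-q_v^{2n-1}y_i^{-1}X)$ if formally $h_{v^c}(X)=\prod_i(1-y_iX)$. See [Sch, §V.2] and [NT, §5].

**Theorem 3.1** (Newton–Thorne [NT, §5], building on [Sch]). *Let $\tilde K$ be a small level for $G$ that is standard hyperspecial outside $S$, and let $\mathbf a$ be a dominant weight. Let $\tilde C$ be $R\Gamma_c(X^G_{\tilde K},M_{\mathbf a})$ or $R\Gamma(X^G_{\tilde K},M_{\mathbf a})$. Then there is a continuous $2n$-dimensional determinant $\tilde D$ of $G_{F,S}$, with values in $\mathbb T(\tilde C)$, such that $\tilde D(1-X\mathrm{Frob}_v)=\tilde h_v(X)$ for all $v$ outside $S$.*

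This theorem involves no nilpotent ideal. In [NT] the ideal enters afterwards, in passing to the boundary.

### 3.2. Reductions

Call $M_\lambda$ and its dual *standard lattices*, and likewise for $G$.

For either group, Poincaré duality makes $R\Gamma(X,V)$ dual to $R\Gamma_c(X,V^\vee)$, up to shift. The transpose of $[KgK]$ is $[Kg^{-1}K]$. This inverts Satake parameters. So it replaces each reciprocal root $y$ of a Hecke polynomial of degree $N'$ by $q_v^{N'-1}/y$. On determinants, this is dualizing and twisting by a power of the cyclotomic character.

Consequently Theorem 3.1 holds for $R\Gamma_c$ with coefficients in any standard lattice. For the same reason, it suffices to prove Theorem 2 for $C=R\Gamma_c(X_K,W)$ with $W$ a standard lattice. Let $\lambda$ be the highest weight of $W$.

The character $g\mapsto|\det g|_f\,N_{F/\mathbb Q}(\det g_p)\in\mathbb Z_p^\times$ is trivial on $\mathrm{GL}_n(F)$. Multiplying functions in $\mathcal A_K(W)$ by a power of it shifts all entries of $\lambda$ equally, and twists the $h_v$ by a power of the cyclotomic character. So we may assume that all entries of $\lambda$ are $\le0$. Then
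$$\mathbf a_\tau=(-\lambda_{\tau c,n},\dots,-\lambda_{\tau c,1},\lambda_{\tau,1},\dots,\lambda_{\tau,n})$$
is dominant for $G$, where $\tau$ runs over a CM type.

Let $V$ be the standard lattice of highest weight $\mathbf a$, of the same kind as $W$. Decompose it into weight spaces for the centre of the Levi subgroup. The space containing the highest weight is an $M$-direct summand, is fixed by $U$, and is isomorphic to $W$ [J, II.5.21].

Finally, put $\mathbb T_m=\mathbb T(C\otimes^{L}\mathcal O/\varpi^m)$, a finite ring. The complex $C$ is perfect. An endomorphism of $C$ that vanishes mod $\varpi^m$ lies in $\varpi^m\operatorname{End}(C)$. By compactness, $\mathbb T(C)=\varprojlim\mathbb T_m$. By uniqueness, it suffices to construct $D$ over $\mathbb T=\mathbb T_m$ for each fixed $m$.

### 3.3. Determinants of dimension $2n$

For an odd prime $\ell\notin S$, let $\kappa_\ell:G_F\to\mathbb Z_\ell$ define the cyclotomic $\mathbb Z_\ell$-extension. It is totally ramified above $\ell$ and unramified elsewhere. For $v\nmid\ell$, the element $\kappa_\ell(\mathrm{Frob}_v)$ is nonzero and depends only on $q_v$.

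**Proposition 3.2.** *Let $\chi$ be a finite-order character factoring through $\kappa_\ell$. Put $\mathcal O'=\mathcal O[\chi]$ and $\chi(v)=\chi(\mathrm{Frob}_v)$. There is a continuous determinant $D_\chi$ of $G_{F,S\cup\{\ell\}}$, with values in $\mathbb T\otimes_{\mathcal O}\mathcal O'$, such that*
$$D_\chi(1-X\mathrm{Frob}_v)=h_v(\chi(v)X)\,h^*_v(\chi(v)^{-1}X)$$
*for all $v$ outside $S\cup\{\ell\}$.*

*Proof.* Extend coefficients to $\mathcal O'/\varpi^m$, and view $\chi$ as an idele class character. Define $K'\subset K$ by replacing $K_v$ with the kernel of $\chi_v\circ\det$ for each $v\mid\ell$. The index is a power of $\ell$.

Multiplication by $\chi\circ\det$ gives a morphism
$$\mu:R\Gamma_c(X_K,W)\to R\Gamma_c(X_{K'},W).$$
It has a left inverse: divide by $\chi\circ\det$ and average over $K/K'$. It satisfies $t\mu=\mu\,\mathrm{tw}(t)$, where $\mathrm{tw}(T_{v,j})=\chi(v)^jT_{v,j}$.

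Apply Lemma 2.3 at the places above $S\cup\{\ell\}$. This gives a small level $\tilde K$ for $G$ that satisfies the hypotheses of Theorem 1 and has $\tilde K\cap M_f=K'$. Then
$$E\mu:R\Gamma_c(X_K,W)[-1]\to R\Gamma_c(X^G_{\tilde K},V)$$
has a left inverse, and $tE\mu=E\mu\,\mathrm{tw}(\mathcal S(t))$.

If $t$ is zero on the target in the derived category, composing with the left inverse shows that $\mathrm{tw}(\mathcal S(t))$ is zero on the source. (The left inverse need not be Hecke-equivariant.) So $\mathrm{tw}\circ\mathcal S$ induces a homomorphism from the Hecke algebra of the target to $\mathbb T\otimes\mathcal O'$. Push the determinant of Theorem 3.1 along it, and use (5). ∎

### 3.4. Extracting the factor of dimension $n$

What remains is a version of the twisting argument of [HLTT] and [Sch, §V.3]. We give it in full, to show that it introduces no nilpotent ideal.

**Lemma 3.3.** *Let $\zeta$ be a unit in a commutative ring such that $\zeta^a-1$ is a unit for $1\le a\le 2n$. Two polynomials $h,h^*$ of degree $\le n$ with constant term $1$ are determined by the products $h(\zeta^aX)h^*(\zeta^{-a}X)$ for $0\le a\le2n$.*

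*Proof.* By Vandermonde's formula, these products determine the Laurent polynomial $h(YX)h^*(Y^{-1}X)$. Its coefficients of $Y^jX^j$ and $Y^{-j}X^j$ are the $j$-th coefficients of $h$ and $h^*$. ∎

The lemma applies to any root of unity in $\mathcal O'$ whose order is a power of $\ell$ greater than $2n$.

**Lemma 3.4.** *There are a finite quotient $\Delta$ of $G_{F,S}$ and a function $g\mapsto(h_g,h_g^*)\in\mathbb T[X]^2$ on $\Delta$ whose value at $\mathrm{Frob}_v$ is $(h_v,h_v^*)$, for every $v$ outside $S$.*

*Proof.* Let $\Omega_\ell\subset G_{F,S\cup\{\ell\}}$ be the open set where $\kappa_\ell\ne0$. It contains all Frobenius elements.

Given $g\in\Omega_\ell$, choose $\chi$ such that $\chi(g)$ has order $>2n$. Near $g$, the character $\chi$ is constant, and so are the characteristic polynomials of $D_{\chi^a}$ for $0\le a\le 2n$. By Lemma 3.3, the pair $(h_v,h_v^*)$ is the same for all Frobenius elements near $g$. By Chebotarev, there is therefore a unique locally constant function $\Phi_\ell$ on $\Omega_\ell$ with $\Phi_\ell(\mathrm{Frob}_v)=(h_v,h_v^*)$.

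Take a second odd prime $\ell'\notin S$. Pull back $\Phi_\ell$ and $\Phi_{\ell'}$ to $G_{F,S\cup\{\ell,\ell'\}}$. By Chebotarev, they agree where both are defined. Let $I_\ell$ and $I_{\ell'}$ be the closed normal subgroups generated by inertia above $\ell$ and above $\ell'$. Then $\Phi_\ell$ is invariant under $I_{\ell'}$, and $\Phi_{\ell'}$ is invariant under $I_\ell$.

Suppose that $x\in I_\ell$ and that $\kappa_\ell$ is nonzero at both $g$ and $gx$. Choose $y\in I_{\ell'}$ with $\kappa_{\ell'}(yg)\neq0$. Then
$$\Phi_\ell(g)=\Phi_\ell(yg)=\Phi_{\ell'}(yg)=\Phi_{\ell'}(ygx)=\Phi_\ell(ygx)=\Phi_\ell(gx).$$
So $\Phi_\ell$ descends along the open surjection $\Omega_\ell\to G_{F,S}$ to a locally constant function. This function factors through a finite quotient $\Delta$. By symmetry $\Phi_{\ell'}$ descends too, and to the same function. This gives the required values at $v\mid\ell$ as well. ∎

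Now fix $\chi$ of order $s>2n$. Inertia at $\ell$ shows that $G_{F,S\cup\{\ell\}}\to\Delta\times\mu_s$ is onto. By Chebotarev and (D1), $D_\chi$ descends to $\Delta\times\mu_s$, and
$$D_\chi(1-X(g,\zeta))=h_g(\zeta X)\,h^*_g(\zeta^{-1}X). \tag{6}$$

Let $\mathbb T'$ be a local factor of $\mathbb T\otimes\mathcal O'$. Since $p\nmid s$, there is an isomorphism
$$\mathbb T'[\Delta\times\mu_s]\cong\prod_{a\in\mathbb Z/s}\mathbb T'[\Delta],\qquad (g,\zeta)\mapsto(\zeta^ag)_a .$$
By (D2), there are determinants $D_a$ of $\Delta$, of some dimensions $d_a$, such that the left side of (6) equals $\prod_aD_a(1-\zeta^aXg)$.

At $(g,\zeta)=(1,1)$, equation (6) gives $h_1h_1^*=(1-X)^{2n}$. So $h_1$ and $h_1^*$ both reduce to $(1-X)^n$ over the residue field. Taking $g=1$ and $\zeta$ primitive, we get
$$\prod_a(1-\zeta^aX)^{d_a}=(1-\zeta X)^n(1-\zeta^{-1}X)^n$$
over the residue field. Hence $d_1=d_{-1}=n$, and all other $d_a$ vanish.

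Equation (6) now reads
$$D_1(1-\zeta Xg)\,D_{-1}(1-\zeta^{-1}Xg)=h_g(\zeta X)\,h_g^*(\zeta^{-1}X)\qquad(\zeta\in\mu_s).$$
By Lemma 3.3, $D_1(1-Xg)=h_g(X)$.

Taking the product over the local factors gives an $n$-dimensional determinant of $\Delta$ over $\mathbb T\otimes\mathcal O'$. Its characteristic polynomials $h_g$ lie in $\mathbb T[X]$, so it descends to $\mathbb T$ by (D1). This proves Theorem 2. ∎

## 4. Proof of Theorem 3

Condition (1) would force us to raise the level. So we work at the exact level, and eliminate the other terms of (4) in a different way.

### 4.1. Comparison with group homology

Take $G=\mathrm{GL}_n$ over $\mathbb Q$ and $\Lambda=\mathbb F$. Let $S$ be the set of primes dividing $pN$, or any larger finite set. Let $K_0(N)$ and $K_1(N)$ be the subgroups of $\mathrm{GL}_n(\widehat{\mathbb Z})$ with first row congruent mod $N$ to $(*,0,\dots,0)$ and to $(1,0,\dots,0)$ respectively. Put
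$$\Gamma^\pm=K_0(N)\cap \mathrm{GL}_n(\mathbb Q),\qquad V=F(\lambda),\qquad V_\varepsilon=V\otimes\varepsilon,$$
and let $\operatorname{sgn}$ be the sign of the determinant.

With our conventions, the classical operator $T(\ell,j)$ is the adelic double coset of $\operatorname{diag}(1,\dots,1,\ell,\dots,\ell)^{-1}$, with $j$ entries equal to $\ell$. A Galois representation $\tau$ defines a maximal ideal $\mathfrak m_\tau$ of the Hecke algebra. All cohomology below is finite-dimensional in each degree. So an eigensystem occurs exactly when the corresponding localization is nonzero.

Homology and cohomology carry the same eigensystems:
$$H_*(\Gamma,V_\varepsilon)_{\mathfrak m}\ne0\iff H^*(\Gamma,V_\varepsilon)_{\mathfrak m}\neq0\qquad(\Gamma=\Gamma_0(N)\text{ or }\Gamma^\pm). \tag{7}$$
Indeed, linear duality replaces $V_\varepsilon$ by its dual and inverts double cosets. The automorphism $g\mapsto w\,{}^tg^{-1}w^{-1}$, with $w=\operatorname{diag}(N,1,\dots,1)$, preserves $\Gamma$ and undoes both changes. Compare [AS, Proposition 2.8].

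We also use the following standard fact. If $\tau$ is irreducible and $Q$ is a proper parabolic subgroup, then for any level $K$ maximal outside $S$ and any finite-dimensional smooth $V'$,
$$H^*(Q(\mathbb Q),\mathcal A_K(V'))_{\mathfrak m_\tau}=0. \tag{8}$$
For neat $K$ this is the cohomology of a Borel–Serre stratum. Its eigensystems come from the Levi quotient of $Q$, so they have reducible Galois representations; see [NT, §4]. The general case follows by Hochschild–Serre. This uses the Galois representations of [Sch] for $\mathrm{GL}_{n'}$ over $\mathbb Q$ with $n'<n$. For $n\le3$ it needs only classical results.

**Lemma 4.1.** *For every maximal ideal $\mathfrak m$,*
$$H^*(C_G(K_0(N),V_\varepsilon))_{\mathfrak m}\neq0\iff H_*(\Gamma^\pm,V_\varepsilon\otimes\operatorname{sgn}^{n-1})_{\mathfrak m}\ne0 .$$

*Proof.* Let $K'$ be the kernel of $K_0(N)\to\Delta=\mathrm{GL}_n(\mathbb Z/p^2)$. It is neat. Let $Y=R\Gamma_c(X_{K'},V_\varepsilon)_{\mathfrak m}$, an object of the bounded derived category of $\mathbb F[\Delta]$-modules.

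Up to shift, the left side is $H^*(\Delta,Y)$. The orientation character of the symmetric space is $\operatorname{sgn}^{n-1}$. So, by Poincaré duality on $X_{K'}$, the right side is $H_*(\Delta,Y)$, up to shift.

If either group vanishes, then the Tate cohomology $\hat H^i(\Delta,Y)$ vanishes for all $i\gg0$ or for all $i\ll0$. Up to shift, this is the Tate cohomology of a single module, namely a high syzygy of $Y$. Benson, Carlson and Robinson [BCR] proved that if the Tate cohomology of a module over a finite group vanishes in sufficiently many consecutive degrees, then it vanishes in all degrees. So the norm map from $H_*(\Delta,Y)$ to $H^*(\Delta,Y)$ is an isomorphism, and both vanish. ∎

**Lemma 4.2.**

1. *If $H^*(C_G(K_1(N),V))_{\mathfrak m_\rho}\neq0$, then $\rho$ occurs in type $(N,\varepsilon,\lambda)$ for some $\varepsilon$.*
2. *Let $\tau$ be irreducible and occur in type $(N,\varepsilon,\lambda)$. If $n$ is odd, assume that $\varepsilon(-1)(-1)^{|\lambda|}=1$. Then $H^*(C_G(K_1(N),V))_{\mathfrak m_\tau}\ne0$.*

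*Proof.* (1) The complex $C_G(K_1(N),V)$ has a finite filtration with quotients $C_G(K_0(N),V_\varepsilon)$. One of these has nonzero localized cohomology. Apply Lemma 4.1, and then Hochschild–Serre for $\Gamma_0(N)\subset\Gamma^\pm$.

(2) Write $\mathfrak m=\mathfrak m_\tau$. By Hochschild–Serre, it suffices to show that $H=H^*(C_G(K_0(N),V_\varepsilon))_{\mathfrak m}$ is nonzero.

If $n$ is odd, then $\Gamma^\pm=\Gamma_0(N)\times\{\pm1\}$ and $-1$ acts trivially on $V_\varepsilon$. So Lemma 4.1 applies.

Let $n$ be even. By Shapiro's lemma, at least one of $H_*(\Gamma^\pm,V_\varepsilon\otimes\operatorname{sgn})_{\mathfrak m}$ and $H_*(\Gamma^\pm,V_\varepsilon)_{\mathfrak m}$ is nonzero. In the first case Lemma 4.1 applies.

In the second case, $H^*(\Gamma^\pm,V_\varepsilon)_{\mathfrak m}\ne0$ by (7). The augmented chain complex of the building gives an exact sequence from $\mathrm{St}_G$ to $\mathbb Z$. Its intermediate terms are sums of modules $\mathbb Z[G(\mathbb Q)/Q(\mathbb Q)]$ with $Q$ proper. So (8) identifies $H$ with $H^*(\Gamma^\pm,V_\varepsilon)_{\mathfrak m}$, up to shift. ∎

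### 4.2. Choice of data

We now take the notation of Theorem 3, with $n=\sum n_i$ and $N=\prod N_i$. Let $S$ be the set of primes dividing $pN$.

Twisting the coefficients by $\det$ twists the Galois representation by $\omega$, and changes the sign in (a). So we may assume that this sign is $+1$.

Let $P$ be the block *lower* triangular subgroup with Levi subgroup $M=\prod\mathrm{GL}_{n_i}$.

**Hecke operators.** For the lower triangular Borel subgroup, the Satake transform of $h_\ell(X)$ is $\prod_j(1-\ell^{n-j}t_jX)$. Here $t_j$ is the operator $T(\ell,1)$ of the $j$-th factor $\mathrm{GL}_1$. By transitivity, the transform for $P$ is
$$\mathcal S(h_\ell(X))=\prod_i h_{i,\ell}(\ell^{m_i}X), \tag{9}$$
where $h_{i,\ell}$ is the Hecke polynomial of the $i$-th block.

**Weight.** The module $V=F(\lambda)$ is an algebraic representation. Its $A$-weight space containing the highest weight is $V^U\cong W=\bigotimes F(\lambda_i)$ [J, II.2.11]. Let $\alpha$ and $\beta$ be the inclusion and projection of this weight space.

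**Level.** Define row vectors $x_i\in(\mathbb Q/\mathbb Z)^{n_i}$ by their $\ell$-primary parts:
$$x_{i,\ell}=\begin{cases}(\ell^{-\operatorname{ord}_\ell(N_i\cdots N_r)},0,\dots,0)&\text{if }\ell\mid N_i,\\ 0&\text{otherwise.}\end{cases}$$
The tail $(x_i,\dots,x_r)$ has order $N_i\cdots N_r$. Let $K\subset\mathrm{GL}_n(\widehat{\mathbb Z})$ be the stabilizer of $x=(x_1,\dots,x_r)$. As $x$ has order $N$, the group $K$ is conjugate to $K_1(N)$ under $\prod_{\ell\mid N}\mathrm{GL}_n(\mathbb Z_\ell)$. Put $K_M=\prod K_1(N_i)$.

If $b\in K\cap P_f$ has blocks $b_{ji}$, then
$$x_ib_{ii}+\sum_{j>i}x_jb_{ji}=x_i .$$
Multiplying by $N_{i+1}\cdots N_r$ shows that $b_{ii}\in K_1(N_i)$. So $K_M$ contains the image of $K\cap P_f$, as §2.3 requires.

Moreover $K'_M=\prod K_1(N'_i)$, where $N'_i$ is the order of $x_i$. This is a multiple of $N_i$ with the same prime factors. Hence
$$[K_M:K'_M]=\prod_i(N'_i/N_i)^{n_i}\quad\text{is prime to }p. \tag{10}$$

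Let $\mathfrak m$ be the maximal ideal of the Hecke algebra of $M$ defined by $(\tau_1,\dots,\tau_r)$. Put
$$H=H^*(C_M(K_M,W)),\qquad H'=H^*(C_M(K'_M,W)).$$
Their localizations at $\mathfrak m$ are direct summands. By Lemma 4.2(2) and the Künneth formula, $H_{\mathfrak m}\ne0$.

### 4.3. Injectivity

**Proposition 4.3.** *The composite $H_{\mathfrak m}\subset H\xrightarrow{RE}H'\to H'_{\mathfrak m}$ is injective.*

*Proof.* Group the terms of (4) by double cosets $\delta=P(\mathbb Q)\gamma M(\mathbb Q)$. This gives $RE=\sum_\delta\Psi_\delta$, where each $\Psi_\delta$ is a chain map. The sum is finite, because $M(\mathbb Q)$ has finitely many orbits on the flags stable under $A$.

The trivial double coset gives restriction from $K_M$ to $K'_M$. This is injective by (10). We show that every other $\Psi_\delta$ induces zero from $H_{\mathfrak m}$ to $H'_{\mathfrak m}$. Put $Q=M\cap\gamma^{-1}P\gamma$, a parabolic subgroup of $M$.

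*Case 1: $Q\neq M$.* For an $M(\mathbb Q)$-conjugate $Q'$ of $Q$, let $\mathrm{St}_{Q'}$ be the Steinberg module of its Levi quotient. View its elements as functions supported on the chambers contained in $Q'$. Put
$$I=\bigoplus_{Q'}\mathrm{St}_{Q'},\qquad\text{so that}\qquad\mathrm{St}_M\subset I\subset\mathbb Z[\mathcal B_M].$$

Let $z\in I$ and $\gamma'\in\delta$. The element $\pi(\gamma'\iota z)$ depends only on the values of $z$ on the chambers contained in $Q'=M\cap\gamma'^{-1}P\gamma'$. By the surjectivity in Lemma 2.2, applied to $Q'\subset M$, some element of $\mathrm{St}_M$ takes the same values there. So $\pi(\gamma'\iota z)\in\mathrm{St}_M$.

The formula for $\Psi_\delta c$ therefore makes sense for all $z\in I$. Writing $\mathcal A'=\mathcal A_{K'_M}(W)$, we conclude that on cohomology $\Psi_\delta$ factors through the Hecke-equivariant map
$$\operatorname{Ext}^*_{M(\mathbb Q)}(I,\mathcal A')\to H'.$$

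By Solomon–Tits, $I$ has a finite right resolution by finite sums of modules $\mathbb Z[M(\mathbb Q)/Q''(\mathbb Q)]$, with $Q''\subset Q$ parabolic. Each $Q''$ is proper in at least one block. So $H^*(Q''(\mathbb Q),\mathcal A')_{\mathfrak m}=0$, by (8) and the Künneth formula. Thus the Ext group vanishes at $\mathfrak m$, and $\Psi_\delta$ has no component in $H'_{\mathfrak m}$.

*Case 2: $Q=M$.* The flag stabilized by $\gamma^{-1}P\gamma$ then consists of sums of blocks. So we may take $\gamma$ to be the matrix of a permutation $w\ne1$ of blocks of equal size. It normalizes $M$, and $\delta=P(\mathbb Q)\gamma$. Suppose that $\Psi_\delta$ induces a nonzero map $H_{\mathfrak m}\to H'_{\mathfrak m}$.

Then $u_\gamma\neq0$, so $\gamma\in P_fK$. Write $\gamma=bk$ with $b\in P(\widehat{\mathbb Z})$ and $k\in K$. We may take $b_\ell=1$ for all $\ell\nmid N$, in particular for $\ell=p$. Then
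$$(u_\gamma\varphi)(m)=\beta\big(\alpha(\varphi(\gamma m\gamma^{-1}\bar b))\,\gamma\big). \tag{11}$$
We draw three conclusions.

*(i) $w$ fixes every $i$ with $N_i>1$.* We have $x\gamma^{-1}=xb^{-1}$, and $P(\widehat{\mathbb Z})$ preserves the orders of tails. So the tails of the permuted vector $x\gamma^{-1}$ again have orders $N_i\cdots N_r$. If $\ell\mid N_i$, the $\ell$-part of its $i$-th component must then have the same order as $x_{i,\ell}$. The nonzero $x_{j,\ell}$ have distinct orders, so $w(i)=i$.

*(ii) $\lambda_{w(i)}=\lambda_i$ for all $i$.* The matrix $\gamma$ permutes the $A$-weight spaces of $V$. So (11) vanishes unless $|\lambda_{w(i)}|=|\lambda_i|$ for all $i$. Since $\lambda$ is non-increasing and $n_{w(i)}=n_i$, this forces $\lambda_{w(i)}=\lambda_i$.

*(iii) $\tau_{w(i)}\cong\tau_i$ for all $i$.* By (11), $\Psi_\delta$ is Hecke-equivariant up to the permutation $w$ of the blocks. So $w$ fixes $\mathfrak m$. Now apply Chebotarev and Brauer–Nesbitt.

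Choose $i$ with $w(i)\ne i$. Then $w$ also moves $j=w(i)$, and the pair $i,j$ contradicts hypothesis (b). ∎

*Proof of Theorem 3.* Take an eigenvector $\xi\in H_{\mathfrak m}$. By Proposition 4.3, $E\xi\neq0$. By (3) and (9), $E\xi$ is an eigenvector in $H^*(C_G(K,V))$ with the eigensystem of $\rho=\bigoplus\tau_i\otimes\omega^{m_i}$. By Lemma 4.2(1), $\rho$ occurs in type $(N,\varepsilon,\lambda)$ for some $\varepsilon$. Applying (2) to $\rho$ and to each $\tau_i$ gives $\varepsilon=\prod\varepsilon_i$. ∎

### 4.4. Proof of Corollary 4

(1) By (7), we may use homology in place of the cohomology of [ADP]. Let $\rho=\bigoplus\rho_i$ satisfy strict parity for the block-diagonal Levi subgroup. This means that complex conjugation is conjugate, within that subgroup, to $\pm\operatorname{diag}(1,-1,1,\dots)$.

Put $\tau_i=\rho_i\otimes\omega^{-m_i}$. Complex conjugation acts on each $\tau_i$ by an alternating diagonal matrix, whose last entry $t$ is independent of $i$. For odd $n_i$ its determinant is $t(-1)^{(n_i-1)/2}$. By (2), the sign in (a) equals $t$. So (a) holds.

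The conjecture is invariant under twisting by $\omega$ [ADP, Theorem 3.6]. By [ADP, Definition 2.23], the weights predicted for $\rho$ are, mod $p-1$, the concatenations of those predicted for the $\tau_i$. By [ADP, Definition 2.5], the conjecture asserts occurrence for some restricted representative of each predicted class mod $p-1$.

Choose representatives $\lambda_i$ in which the $\tau_i$ occur. Shift them by multiples of $p-1$ so that $\lambda$ is restricted and drops strictly between blocks. Serre's level and nebentype are multiplicative in direct sums, so Theorem 3 gives the result.

(2) Characters occur by class field theory. Odd irreducible two-dimensional representations occur at their Serre level by Serre's conjecture [KW, Ki], Eichler–Shimura, and passage to a simple subquotient of the coefficients. For $p>3$ they satisfy the conjecture of [ADP], by [ADP, Theorem 3.7]. Order the constituents so that the characters alternate in parity. Then strict parity holds, and the argument for (1) applies. The last assertion is a case of (1).

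(3) Here $(n_1,n_2)$ is $(2,1)$ or $(1,2)$, so conditions (a) and (b) are vacuous. The weights listed in [AD1, Conjecture 2.4] are restricted concatenations of a Serre weight of the two-dimensional block with a weight of the character. So Theorem 3 gives all of them.

It remains to check that the class lies in $H_3$. For $p>3$ and $n\le3$ there is no $p$-torsion in $\mathrm{GL}_n(\mathbb Z)$. So Poincaré duality gives
$$H^q(C_G(K_0(N),V_\varepsilon))\cong H_{n(n-1)/2-q}(\Gamma^\pm,V_\varepsilon\otimes\operatorname{sgn}^{n-1}).$$
Characters occur in $H_0$, and irreducible two-dimensional representations occur only in $H_1$. So we may take $\xi$ of degree $q=0$, and then $E\xi$ has degree $0$. In degree $0$, passing from $K_1(N)$ to $K_0(N)$ amounts to taking an eigenspace of the diamond operators. We thus obtain an eigenclass in $H_3(\Gamma^\pm,V_\varepsilon)$, which is a direct summand of $H_3(\Gamma_0(N),V_\varepsilon)$. ∎
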